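# Exact $(k-2)$-degree bounds for tight Hamilton cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ and all sufficiently large $n$, we show that an $n$-vertex $k$-graph has a tight Hamilton cycle whenever every set of $k-2$ vertices lies in fewer than $\lfloor\frac{n-k+4}{3}\rfloor\lfloor\frac{2n-2k+1}{3}\rfloor$ non-edges. This bound is best possible for every such $k$ and $n$. It gives the exact form of the asymptotic $5/9$ theorems of Reiher, Rödl, Ruciński, Schacht and Szemerédi ($k=3$), and of Lang and Sanhueza-Matamala and Polcyn, Reiher, Rödl and Schülke (all $k$). We also obtain the exact threshold for tight Hamilton paths. The proof works in a limit of counterexamples, where the obstructions to connectivity can be classified completely, and reduces the exact count in every uniformity to one in 3-graphs.

## 1 Introduction

Dirac's theorem [4] gives the exact minimum degree that forces a Hamilton cycle in a graph. Its hypergraph analogues have been studied intensively (see the survey [22]), but most are known only up to an error term. This paper removes the error term for tight cycles under a minimum $(k-2)$-degree condition.

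A *$k$-graph* is a $k$-uniform hypergraph. A *tight Hamilton cycle* is a cyclic ordering of its vertices in which every $k$ consecutive vertices form an edge. Tight paths and tight walks are defined similarly. The *minimum $d$-degree* $\delta_d(H)$ is the least number of edges containing a set of $d$ vertices.

The co-degree case $d=k-1$ was raised by Katona and Kierstead [9]. Rödl, Ruciński and Szemerédi solved it asymptotically for all $k$ [23] and exactly for $k=3$ [24]. An exact solution for all $k$ has been announced by Lang, Letzter, Ranganathan and Sanhueza-Matamala (see [25]). For exact co-degree results on $\ell$-cycles, see [18] and its references. Letzter and Ranganathan [15] determined, to within one, the corresponding thresholds for the *supported* co-degree, which ignores sets lying in no edge. Their work, and the scarcity of exact results that they point out, is our starting point.

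Below the co-degree the problem is harder, since a set of $k-1$ vertices may have very few extensions and paths cannot be grown greedily. After Cooley and Mycroft [3] found almost spanning cycles, Reiher, Rödl, Ruciński, Schacht and Szemerédi [21] proved that $\delta_1(H)\ge(5/9+o(1))\binom n2$ suffices in 3-graphs. The bound $\delta_{k-2}(H)\ge(5/9+o(1))\binom n2$ was then established for $k=4$ in [19], and for all $k$ by Lang and Sanhueza-Matamala [12] and by Polcyn, Reiher, Rödl and Schülke [20]. A construction of Han and Zhao [8] shows that $5/9$ is optimal. Asymptotic results for smaller $d$ appear in [13, 16].

Exact $(k-2)$-degree thresholds are known for $\ell$-cycles with $\ell<k/2$ [7, 1]. For tight cycles we know of no earlier exact threshold for any $d<k-1$. Our main result supplies one in every uniformity. Put
$$M(N)=\left\lfloor\frac{N+1}{3}\right\rfloor\left\lfloor\frac{2N-5}{3}\right\rfloor .$$

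**Theorem 1.1.** *Let $k\ge3$ and let $n$ be sufficiently large. Every $n$-vertex $k$-graph $H$ with*
$$\delta_{k-2}(H)>\binom{n-k+2}{2}-M(n-k+3)$$
*has a tight Hamilton cycle. For every such $k$ and $n$, the statement is false with $\ge$ in place of $>$.*

A $k$-graph has a tight Hamilton path if and only if adding a vertex that forms an edge with every $(k-1)$-set creates a tight Hamilton cycle. Our extremal example has such a vertex, so we also get the following.

**Corollary 1.2.** *For $k\ge3$ and large $n$, the condition $\delta_{k-2}(H)>\binom{n-k+2}{2}-M(n-k+4)$ forces a tight Hamilton path, and it is best possible.*

If $k=3$ and $3\mid n$, then $M(n+1)=\binom{2n/3}{2}$. So the exact vertex degree threshold for perfect matchings, due to Khan [10] and to Kühn, Osthus and Treglown [11], already forces a tight Hamilton path.

As in [15], we separate a non-extremal argument from an exact analysis of the obstructions. From [3, 12, 21] we borrow the idea of working with the largest component of each link, and our absorbers adapt those of [19, 20]. The new ingredients are a classification of all obstructions to connectivity and a way of lifting an exact argument from 3-graphs to $k$-graphs. We use compactness, so the proof gives no explicit bound on $n$.

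**Organisation of the paper.** Section 2 contains the construction, three key propositions and an overview. Section 3 collects tools, and Section 4 describes the connectivity structure. The propositions are proved in Sections 5, 6 and 7. We close with open problems in Section 8.

## 2 Overview

Throughout, we write
$$d=k-2,\qquad N=n-k+3,\qquad q_0=\lfloor (N+1)/3\rfloor,\qquad p_0=N-1-q_0,$$
so that $M:=M(N)=(p_0-1)q_0$. For a $d$-set $S$, let $m(S)$ be the number of non-edges containing $S$. The hypothesis of Theorem 1.1 says that $m(S)<M$ for all $S$. Given disjoint vertex sets $A$ and $B$, the *level* $\ell(U)$ of a set or tuple $U$ is its number of entries in $B$.

### 2.1 Extremal construction

We add a universal vertex, as in [9], to the construction of [8].

**Example 2.1.** Let $j=\lfloor k/3\rfloor$ and $V=A\sqcup B\sqcup\{z\}$, where $|A|=p_0+k-j-2$ and $|B|=q_0+j-1$. The non-edges are the $k$-subsets of $A\cup B$ of level $j$. A $d$-subset of $A\cup B$ of level $j-1$, $j$ or $j-2$ lies in $(p_0-1)q_0$, $\binom{p_0}{2}$ or $\binom{q_0+1}{2}$ non-edges, respectively, and all other $d$-sets lie in none. As $p_0\le2q_0$, we have $\max_S m(S)=M$.

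Deleting $z$ from a tight Hamilton cycle would leave a tight path spanning $A\cup B$. Consecutive edges differ in level by at most one, so all edges of this path have level below $j$, or all have level above $j$. Hence $|B|\le\frac{j-1}{k}n+O(1)$ or $|B|\ge\frac{j+1}{k}n-O(1)$. Both are false, since $|B|=n/3+O(1)$.

### 2.2 Proof of the main result from three key propositions

Suppose that the first assertion of Theorem 1.1 fails for some $k$. Take counterexamples of increasing order, and let $H$ be their ultraproduct along a non-principal ultrafilter. Thus $H$ is an internal $k$-graph on a set $V$ of hyperfinite size $n$, with $m(S)<M$ for every $d$-set $S$ and with no internal tight Hamilton cycle. Each power of $V$ carries its Loeb probability measure $\mu$ (see Section 3.1). We keep this $H$ for the rest of the paper.

The *link* of a $d$-set $S$ is $L_S=\{(x,y):S\cup\{x,y\}\in H\}$. Every link has measure at least $5/9$. A *split* is a partition $V=A\sqcup B$ into internal sets with $\mu(A)=2/3$. It defines two graphs of measure exactly $5/9$:
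$$\mathsf K_A=A^2\cup B^2,\qquad \mathsf I_A=V^2\setminus A^2 .$$

A *wall* $(A,j)$ consists of a split and an integer $1\le j\le d$ such that almost every $k$-tuple of level $j$ is a non-edge. An ordered $(k-1)$-tuple $\mathbf p$ *exits down* if, for some finite $L\ge k$, there is a positive measure of $\mathbf x\in V^L$ for which $\mathbf{px}$ is a tight walk whose last edge has level $j-1$. It *exits up* if the same holds with level $j+1$. A *crossing* of the wall is a finite tight path whose last $k-1$ vertices exit in one direction, and whose first $k-1$ vertices, read backwards, exit in the other.

For $k=3$, a *space barrier* is a split in which either almost every $b\in B$ has link $\mathsf K_A$ (the *first kind*), or almost every $a\in A$ has link $\mathsf I_A$ (the *second kind*).

**Proposition 2.2.** *Suppose that every wall has two disjoint crossings and, if $k=3$, that there is no space barrier. Then $H$ has a tight Hamilton cycle.*

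**Proposition 2.3.** *Every wall has two disjoint crossings.*

**Proposition 2.4.** *If $k=3$ and there is a space barrier, then $H$ has a tight Hamilton cycle.*

Together these give a contradiction, and with Example 2.1 they prove Theorem 1.1.

### 2.3 Proof overviews

For Proposition 2.2, we show that the large components of the links can be separated from each other only by walls. There may be several walls, but at most one passes near the $d$-tuples of average level. We build the cycle by absorption on the two sides of this wall, and cross it twice. This part uses only that links have measure at least $5/9$.

For Proposition 2.3, we fix $k-3$ typical vertices next to the wall and count exactly in their 3-uniform link. The configurations found there may contain atypical vertices. To turn them into crossings, we show that an atypical set either yields a crossing or behaves exactly like a typical set, possibly of another level.

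Proposition 2.4 is a direct count. The cycle essentially repeats the pattern $ABA$, and the degree condition provides enough short paths to correct the sizes of $A$ and $B$.

## 3 Preliminaries

### 3.1 Notation and the limit

We write $Q+u$ and $Q-u$ for adding and removing a vertex. *Finite* means finite in the standard sense, and $o(1)$ denotes an infinitesimal. Equalities and inclusions between measurable sets hold up to null sets.

We use the following standard facts (see [5]).

- Every measurable set is almost equal to an internal set, and every bounded measurable function is almost equal to the standard part of an internal function.
- The measure is invariant under permuting coordinates, and Fubini's theorem holds.
- (*Saturation.*) Countably many internal conditions can be met simultaneously if any finitely many of them can. In particular, a quantity that is infinitesimal at every point of an internal set is uniformly so. If it is non-infinitesimal at every point, its absolute value has a positive standard lower bound.

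A *generic* vertex or tuple is one chosen outside a null set that may depend on earlier choices. Let $X\subseteq V^r$ have positive measure. By Fubini's theorem, any entry of a generic element of $X$ can be replaced in a positive measure of ways without leaving $X$. By Hölder's inequality, the complete $r$-partite configurations of any fixed size in $X$ have positive measure. We use both facts freely.

### 3.2 Graphs of density $5/9$

Let $L\subseteq V^2$ be symmetric and internal, with $\mu(L)\ge5/9$. Call $C\subseteq V$ *closed* if $L\cap(C\times(V\setminus C))$ is null. A closed set of measure $c$ satisfies $c^2+(1-c)^2\ge5/9$, so $c\le1/3$ or $c\ge2/3$.

Two closed sets of measure at least $2/3$ intersect in another such set. Otherwise $V$ would split into three closed sets of measure at most $1/3$, giving $\mu(L)\le1/3$. Hence there is a smallest closed set $C(L)$ of measure at least $2/3$, and every closed set contains it or is disjoint from it. Put $R(L)=L\cap C(L)^2$. For links we write $C_S$ and $R_S$.

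Parts (b) and (c) below identify the cases of equality in facts used in [3, 12].

**Lemma 3.1.** *Let $L$ and $L'$ be as above.*

(a) *If $x\in X\Leftrightarrow y\in Y$ for almost every $(x,y)\in L$, then $X$ and $Y$ both contain $C(L)$ or are both disjoint from it.*

(b) *If $R(L)\cap R(L')$ is null, then $\{L,L'\}=\{\mathsf K_A,\mathsf I_A\}$ for some split.*

(c) *Let $C$ be closed with $\mu(C)\ge2/3$. Suppose that $w:V\to[0,1]$ satisfies $w(x)+w(y)\ge1$ almost everywhere on $L\cap C^2$. Then $\int w\ge1/3$. If equality holds, then $(L,w)$ is $(\mathsf K_A,\frac12\mathbf 1_A)$ or $(\mathsf I_A,\mathbf 1_B)$ for some split.*

(d) *If, for some split, almost every $a\in A$ has a null neighbourhood in $A$ or in $B$, then $L\in\{\mathsf K_A,\mathsf I_A\}$.*

*Proof.* (a) The sets $X\cap Y$, $X\triangle Y$ and $V\setminus(X\cup Y)$ are closed, so one of them contains $C(L)$. If $X\triangle Y$ does, then $R(L)$ is bipartite. With $c=\mu(C(L))$, this gives $\mu(L)\le c^2/2+(1-c)^2\le1/2$, a contradiction.

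(b) Let $1-s$ and $1-s'$ be the measures of $C(L)$ and $C(L')$. Then
$$\tfrac{10}9-s^2-s'^2\le\mu\big(C(L)^2\cup C(L')^2\big)\le1-2ss',$$
so $|s-s'|\ge1/3$. Say $s=1/3$ and $s'=0$, and put $A=C(L)$. Then $L\subseteq\mathsf K_A$, so $L=\mathsf K_A$. It follows that $L'\subseteq\mathsf I_A$, so $L'=\mathsf I_A$.

(c) Let $c=\mu(C)$. For $0<s<1/2$, let $u$ and $h$ be the measures of the subsets of $C$ where $w>1-s$ and where $s\le w\le1-s$. Almost every edge in $C$ meets the first set or lies inside the second, so
$$\tfrac59\le(1-c)^2+2cu-u^2+h^2 .$$
Suppose $2u+h\le2/3$. Replacing $h$ by $2/3-2u$ gives a function that is strictly convex in each of $c\in[2/3,1]$ and $u\in[0,1/3]$. It equals $5/9$ at the corners $(2/3,0)$ and $(1,1/3)$, and $4/9$ at the other two. So $2u+h\ge2/3$ always, with equality only if $(c,u,h)$ is $(2/3,0,2/3)$ or $(1,1/3,0)$. The claims follow from $\int_Cw=\int_0^{1/2}(2u+h)\,ds$.

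(d) Let $x$ be the proportion of $A$ with a non-null neighbourhood in $B$. Then $\frac59\le\frac49(1-x)^2+\frac49x+\frac19$, so $x\in\{0,1\}$. ∎

A $(d-1)$-tuple $T$ is *$A$-divided* if $L_{T+a}=\mathsf K_A$ for almost every $a\in A$ and $L_{T+b}=\mathsf I_A$ for almost every $b\in B$.

**Lemma 3.2.** *If $L_{T+u}\in\{\mathsf K_A,\mathsf I_A\}$ for almost every $u$, then $T$ is $A$-divided.*

*Proof.* For generic $a,a',a''\in A$, the set $T\cup\{a,a',a''\}$ is an edge exactly when $L_{T+a}=\mathsf K_A$. By symmetry, almost all $a\in A$ have the same link. If this link were $\mathsf I_A$, then almost every $L_{T+b}$ would contain both $A^2$ and $A\times B$, which is impossible. So it is $\mathsf K_A$. Then almost every $L_{T+b}$ misses $A^2$, and so equals $\mathsf I_A$. ∎

## 4 Walls and components

### 4.1 How walls are arranged

Let $(A,j)$ be a wall. Since links have measure at least $5/9$, a generic $d$-tuple of level $j-1$ has link $\mathsf K_A$, and one of level $j$ has link $\mathsf I_A$. Hence almost all $k$-tuples of levels $j-1$, $j+1$ and $j+2$ are edges.

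Let $(A',j')$ be another wall. If $A'=A$, it follows that $|j-j'|\ge3$. If $A'\ne A$, then almost no $d$-tuple has level $j-1$ for the first split and $j'-1$ for the second. The sets $A\cap A'$, $A\cap B'$ and $B\cap A'$ are non-null, so this forces $\mu(B\cap B')=0$ and $j+j'-2>d$.

We can therefore fix a partition $V=B_1\sqcup B_2\sqcup B_3$ into internal sets of measure $1/3$ that includes the set $B$ of every wall. The *profile* of a tuple lists its numbers of entries in $B_1,B_2,B_3$.

Put $\kappa=\lfloor k/3\rfloor$. A $d$-tuple is *central* if all entries of its profile lie in $[\kappa-2,\kappa+1]$. A wall $(A,j)$ is *central* if there are central $d$-tuples of level at most $j-1$ and of level at least $j$. In that case $\kappa-1\le j\le\min\{\kappa+1,d\}$. Two central walls would have $|j-j'|\le2$ and $j+j'\le k$, so there is at most one.

If there is a central wall, let $D^-$ and $D^+$ be the sets of central $d$-tuples of level at most $j-1$ and at least $j$. We call these the *zones*. Otherwise there is one zone, consisting of all central $d$-tuples. Any two profiles in a zone are linked by unit moves within that zone, and no such move crosses a wall.

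### 4.2 Invariant sets

The *windows* of an ordered edge are the $k$ tuples formed by $k-1$ cyclically consecutive entries. Call a measurable set $\mathcal A\subseteq V^{k-1}\times\mathbb Z_k$ *invariant* if, for almost every edge $(x_1,\dots,x_k)$ and every *label* $\tau\in\mathbb Z_k$,
$$(x_1,\dots,x_{k-1};\tau)\in\mathcal A\ \Longrightarrow\ (x_2,\dots,x_k;\tau+1)\in\mathcal A .$$
Going once around the edge shows that the converse implication also holds. So the invariant sets form a $\sigma$-algebra.

**Lemma 4.1.** *For every invariant set $\mathcal A$ there is a measurable $\varphi:V^d\to\{0,1\}$ with the following properties.*

(i) *For almost every $S$ and almost every $(x,y)\in R_S$, each window of $(S,x,y)$, with any label, lies in $\mathcal A$ if and only if $\varphi(S)=1$.*

(ii) *The function $\varphi$ is constant on each zone.*

(iii) *Suppose $(A,j)$ is a central wall. For almost every ordered edge of level $j\pm1$, each window, with any label, lies in $\mathcal A$ if and only if $\varphi=1$ on $D^\pm$.*

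*Proof.* **Lines.** For generic $S$, apply Lemma 3.1(a) to $X=\{x:(S,x;\tau)\in\mathcal A\}$ and $Y=\{y:(y,S;\tau-1)\in\mathcal A\}$. Put $\varphi_\tau(S)=1$ if both contain $C_S$, that is, if $\mu(X)>1/2$. Otherwise put $\varphi_\tau(S)=0$.

For generic $(x,y)\in R_S$, the window of $(S,x,y)$ that omits the $i$th entry of $S$, with label $\tau+i$, lies in $\mathcal A$ exactly when $\varphi_\tau(S)=1$. Consequently,
$$\varphi_\tau(S)=\varphi_\tau(S')\ \text{ if generic $S,S'$ differ in one entry and }\mu(R_S\cap R_{S'})>0. \tag{4.1}$$
Fix all entries but one, forming a generic tuple $T$. By (4.1) and Lemmas 3.1(b) and 3.2, there are two possibilities. Either $\varphi_\tau$ is constant in the remaining entry, or $T$ is $A_T$-divided for some split and $\varphi_\tau$ takes one value on $A_T$ and the other on its complement. In the second case we say that $T$ is *cut*.

**Planes.** Suppose $d\ge2$. Fix all entries but two generically, forming a tuple $U$ and a function $\psi(x,y)$. Let $X$ and $Y$ be the sets of $x$ and $y$ for which $\psi(x,\cdot)$ and $\psi(\cdot,y)$, respectively, are cut. If both are null, then $\psi$ is constant.

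Suppose $Y$ is not null. If $X$ were null, then $\psi$ would depend only on $x$. For a single split, $L_{U+x+y}$ would then be $\mathsf K_A$ for $x\in A$ and $\mathsf I_A$ for $x\in B$, contradicting its symmetry in $x$ and $y$. So $X$ is not null.

For almost every $(x,y)\in X\times Y$, the graph $L_{U+x+y}$ determines the splits of both lines through $(x,y)$. It also determines which part contains $x$, and the same part contains $y$. So all cut lines use one split, and $X\cup Y\subseteq P$ for one of its parts $P$. Lines indexed by vertices outside $P$ are constant, so all uncut lines have a common value $c$. Each cut line then has value $c$ outside $P$ and $1-c$ on $P$. It follows that $X=Y=P$, and that $\psi=1-c$ on $P^2$ and $\psi=c$ elsewhere.

Thus $\varphi_\tau$ is symmetric. Moreover, when one entry of a generic cut tuple $T$ varies, the tuple remains cut, with the same split, precisely on one part of that split. Varying the entries in turn shows that the cut tuples with the split $A_T$ have measure at least $3^{1-d}$. So only finitely many splits occur, and for each of them the cut tuples form a union of complete levels. If $T$ is such a tuple, then $(A_T,\ell(T)+1)$ is a wall. This last statement is immediate when $d=1$.

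We conclude that $\varphi_\tau$ depends only on the profile, and can change under a unit move only if the move crosses a wall. In particular, it is constant on each zone.

**Labels.** For generic $T$, consider $Z=\{(x,y):(x,T,y;\tau)\in\mathcal A\}$. Its section at $x$ contains or avoids $C_{T+x}$ according to $\varphi_\tau(x,T)$. Its section at $y$ contains or avoids $C_{T+y}$ according to $\varphi_{\tau+1}(T,y)$.

If both functions are constant, each decides whether $\mu(Z)\ge2/3$ or $\mu(Z)\le1/3$, so they agree. Otherwise $T$ is $A$-divided, and both are constant on $A$ and on $B$. Both then decide membership in $Z$ for generic pairs in $A^2\cup B^2$, so again they agree. Hence $\varphi=\varphi_\tau$ does not depend on $\tau$. This proves (i) and (ii).

**Edges next to the wall.** By (4.1) and symmetry, $\varphi$ is constant on the $d$-tuples of level $j$, and on those of level $j-1$. Both levels contain central tuples, so these constants are the values on $D^+$ and $D^-$.

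Rotate a generic edge of level $j+1$ into the form $(S,x,y)$, with $x$ and $y$ in different parts. Then $S$ has level $j$ and $(x,y)\in R_S=\mathsf I_A$, so (i) applies.

For an edge of level $j-1$, (i) applies directly if $j=1$. If $j\ge2$, the same rotation gives $S$ of level $j-2$. Its link contains $A\times B$ and misses $B^2$. So $R_S=L_S$, and this graph meets $A^2$ in positive measure. By (4.1), $\varphi(S)$ is the value on level $j-1$, and (i) applies again. ∎

Fix a zone $D$. The invariant sets with $\varphi=1$ on $D$ are closed under countable intersections and under shifting labels. So there is a smallest one, and it has the form $\Lambda_D\times\mathbb Z_k$, where we may take $\Lambda_D$ internal. By (ii), every invariant set contains this set or is disjoint from it.

Let $G_D$ be the set of ordered edges with all windows in $\Lambda_D$, and let $G$ be the union of the sets $G_D$. By (i),
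$$(S,x,y)\in G\quad\text{for almost every central $S$ and almost every }(x,y)\in R_S. \tag{4.2}$$

### 4.3 Connecting

A $(k-1)$-tuple $\mathbf p$ is an *outlet* for $D$ if, for some finite $L$, the tight walks $\mathbf{pxq}$ with $\mathbf x\in V^L$ and $\mathbf q\in\Lambda_D$ have positive measure. It is a *$\zeta$-outlet* if there are at least $\zeta n^{L+k-1}$ such walks for some $L\le1/\zeta$. *Inlets* are defined using walks $\mathbf{qxp}$. A path is *connectable* if, for some zone, it begins with an inlet and ends with an outlet.

Every window of a generic edge of $G_D$ is both an inlet and an outlet for $D$. By Lemma 4.1(iii), a crossing of a central wall, read in either direction, begins with an inlet for one zone and ends with an outlet for the other.

**Lemma 4.2.** *For every $\zeta>0$ there is $\theta>0$ with the following property. Let $\mathbf p$ be a $\zeta$-outlet and $\mathbf p'$ a $\zeta$-inlet for the same zone, and let $\tau\in\mathbb Z_k$. Then for some $L\le1/\theta$ with $L\equiv\tau\pmod k$, there are at least $\theta n^L$ tight walks $\mathbf{pxp}'$ with $\mathbf x\in V^L$.*

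*Proof.* Consider the pairs $(\mathbf q;\sigma)$ such that, for some $L\equiv\sigma$, a positive measure of $\mathbf x\in V^L$ make $\mathbf{pxq}$ a tight walk. By Fubini's theorem they form an invariant set. It meets $\Lambda_D\times\mathbb Z_k$ in positive measure, and so contains it. The same argument applies to walks $\mathbf{qxp}'$, with the labels negated.

Concatenating at a generic $\mathbf q\in\Lambda_D$, and using countable additivity, gives a positive measure of walks of some length $L\equiv\tau$. Saturation makes the bounds uniform. ∎

## 5 Absorption: proof of Proposition 2.2

In this section we assume that there is no space barrier if $k=3$.

**Lemma 5.1.** *There is $\gamma>0$ such that, for every internal $Z$ with $\mu(Z)\le\gamma$ and every $\rho>0$, finitely many disjoint connectable paths in $V\setminus Z$ cover all but $\rho n$ of its vertices.*

*Proof.* Suppose that the conclusion fails for some $\gamma$, $Z$ and $\rho$, and put $W=V\setminus Z$. A *cover* is a function to $[0,1]$ whose sum on almost every edge of $G$ is at least 1. We first find a cover of $G[W]$ with $\int_Ww<\mu(W)/k$.

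Fix a small $\xi>0$. Keep only the edges of each $G_D$ whose windows are all $\zeta$-inlets and $\zeta$-outlets. For small $\zeta$, this discards measure at most $\xi$. Apply the weak hypergraph regularity lemma [2] to these sets of ordered edges in $W$, with regularity parameter $\varepsilon\ll\xi$. Form the reduced $k$-graph of sets of clusters that, in some order and for some zone, are regular with density at least $\xi$.

In such a tuple, any $\varepsilon$-proportions of the clusters contain a tight path of linear length. To see this, repeatedly delete $(k-1)$-tuples of small degree, and then extend greedily. This path is connectable. So a fractional matching covering a $(1-\rho/2)$-proportion of the clusters would give the required paths, by a greedy choice.

There is therefore no such matching. Linear programming duality gives $w$ with $\int_Ww\le(1-\rho/2)\mu(W)/k$ that covers all edges of $G[W]$ outside a set of measure $O(\xi)$. Letting $\xi\to0$ and using saturation gives the cover.

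Let $\theta<1/k$ be its essential infimum. Replace $w$ by $\min\{1,(w-\theta)/(1-k\theta)\}$, and put $w=1$ on $Z$. This is a cover of $G$ with essential infimum $0$ and $\int w\le1/k+\gamma$.

Suppose $k\ge4$. Let $\theta_i$ be the essential infimum of $w$ on $B_i$, numbered so that $0=\theta_1\le\theta_2\le\theta_3$. Then $\theta_2+\theta_3\le3\int w$. Choose a central profile $(\kappa+1,c_2,c_3)$ with $c_2-c_3\in\{0,1\}$. Take a generic $S$ with this profile and with total weight at most $c_2\theta_2+c_3\theta_3+\gamma$. By (4.2) and a rescaling of Lemma 3.1(c),
$$1-\gamma-c_2\theta_2-c_3\theta_3\le3\textstyle\int w .$$
Therefore
$$1-\gamma\le3\Big(1+\frac{c_2+c_3}2\Big)\int w\le\frac32(k-\kappa-1)\Big(\frac1k+\gamma\Big).$$
Since $\kappa+1>k/3$, this is false for small $\gamma$.

Now let $k=3$, so that every vertex is central, and suppose that no $\gamma$ works. For each $\gamma$, choose a generic $v$ with $w(v)\le\gamma$. Then $w(x)+w(y)\ge1-\gamma$ almost everywhere on $R_v$. By saturation, there are a cover $w$ of $G$ with $\int w\le1/3$, a vertex $v$ and a set $C$ that satisfy the hypotheses of Lemma 3.1(c) for $L_v$. So $w$ is $\frac12\mathbf 1_A$ or $\mathbf 1_B$.

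Apply Lemma 3.1(c) once more, to the link of a generic vertex of weight $0$. This gives a space barrier of the first or second kind, respectively, which is a contradiction. ∎

Write $v\to u$ if, for some zone $D$, a positive measure of $\mathbf x\in V^{k-1}$ satisfy $(\mathbf x,u)\in G_D$ and $(\mathbf x,v)\in H$. In that case a positive measure of tight paths $\mathbf xu\mathbf x'$ in $G_D$, on $2k-1$ vertices, remain tight paths in $H$ when $u$ is replaced by $v$.

**Lemma 5.2.** *For every vertex $v$ and almost every $u'$, a positive measure of vertices $u$ satisfy $v\to u\to u'$.*

*Proof.* Take a generic $(d-1)$-tuple $T$ whose profile has all entries in $\{\kappa-1,\kappa\}$. Then $T+u$ is central for every $u$. Let $E_u\subseteq L_{T+u}$ be the set of $(x,y)$ such that $(T,u,x,y)$ or $(T,x,y,u)$ lies in $G$. By (4.2), $E_u\supseteq R_{T+u}$ for generic $u$.

Let $U$ be the set of $u$ for which $L_{T+v}\cap E_u$ is non-null. By Fubini's theorem, it suffices to show that, for generic $u'$, the set $L_{T+u}\cap E_{u'}$ is non-null for a positive measure of $u\in U$. For generic $u'\in U$, this follows from Fubini's theorem too.

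Suppose $u'\notin U$. By Lemma 3.1(b), and since $\mathsf K_A$ meets $R(\mathsf I_A)$, there is a split such that $L_{T+v}=\mathsf I_A$ and $L_{T+u}=\mathsf K_A$ for generic $u\notin U$. By Lemma 3.2, $U$ is not null. By Lemma 3.1(b) again, we are done unless $L_{T+u}=\mathsf I_A$ for almost every $u\in U$. In that case $T$ is $A$-divided. For generic $b,b'\in B$ we have $(b',u')\in R_{T+b}$, and so $B^2\subseteq E_{u'}\cap L_{T+u}$. ∎

An *absorber* for $(v_1,\dots,v_k)$ consists of the following, on $4k^2$ distinct vertices:

- a complete $k$-partite subgraph of some $G_D$, with parts $\{x_i,y_i,z_i\}$;
- for each $i$, a vertex $u_i$ and two paths witnessing $v_i\to u_i\to y_i$, with middle vertices $u_i$ and $y_i$.

Its vertices are covered by these $2k$ paths together with the path $x_1\dots x_kz_1\dots z_k$. To absorb, replace each $u_i$ by $v_i$ and each $y_i$ by $u_i$, and use the path $x_1\dots x_ky_1\dots y_kz_1\dots z_k$. The ends of all the paths are unchanged.

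By Lemma 5.2, every $k$-tuple has a positive measure of absorbers, and almost all of them consist of connectable paths. By saturation, there is $\zeta>0$ such that every $k$-tuple has at least $\zeta n^{4k^2}$ absorbers whose paths begin with $\zeta$-inlets and end with $\zeta$-outlets. We use only these.

*Proof of Proposition 2.2.* If there is a central wall, fix two disjoint crossings of it.

Choose an internal null set $\Omega$, avoiding the crossings, with the following property. Whenever two tuples are joined by a positive measure of walks of a given length, infinitely many such walks have disjoint interiors in $\Omega$, without repeated vertices. Such a set exists by saturation. Indeed, a random set of density $1/(2i)$ contains $i$ such interiors for all lengths $L\le i$ and all pairs of tuples joined by at least $n^L/i$ walks.

Let $c>0$ be small in terms of $\zeta$, the constant $\theta$ of Lemma 4.2 and the constant $\gamma$ of Lemma 5.1. Select each $4k^2$-tuple independently with probability $cn^{1-4k^2}$. Discard non-absorbers, intersecting tuples, and tuples that meet $\Omega$ or a crossing. By the Chernoff and Markov inequalities, we obtain at most $2cn$ disjoint absorbers such that every $k$-tuple has at least $2\rho n$ of them, for some $\rho>0$.

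By Lemma 4.2, we can greedily join their paths into at most one connectable path per zone. This uses at most $\gamma n/2$ vertices, and can avoid $\Omega$ and the crossings. By Lemma 5.1, finitely many further connectable paths cover all but $\rho n$ of the remaining vertices outside $\Omega$.

Join all the paths into a cycle through $\Omega$, using Lemma 4.2. If there are two zones, traverse the paths of $D^-$, one crossing, the paths of $D^+$, and then the other crossing. Choose the length of the last connection so that the number of uncovered vertices is divisible by $k$. Fewer than $2\rho n$ vertices are uncovered, so we can absorb them $k$ at a time. ∎

## 6 Crossing a wall: proof of Proposition 2.3

Fix a wall $(A,j)$. A finite set $Q$ *supports a crossing* if every finite set disjoint from $Q$ is avoided by some crossing. Two disjoint sets that support crossings yield two disjoint crossings.

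### 6.1 Regular sets

We define *regular* sets $Q$, of size at most $d$, and their *effective levels* $\lambda(Q)$ recursively. The empty set is regular, with $\lambda(\emptyset)=0$. A non-empty set $Q$ is regular with $\lambda(Q)=\lambda$ if the following hold.

- (R1) For each $u\in Q$, the set $Q-u$ is regular and $\lambda-\lambda(Q-u)\in\{0,1\}$.
- (R2) We have $\lambda\le j$ and $|Q|-\lambda\le k-j-1$.
- (R3) The set $Q\cup U$ is a non-edge for almost every $U\in V^{k-|Q|}$ with $\lambda+\ell(U)=j$.

For generic $U$, we call $\lambda(Q)+\ell(U)$ the effective level of $Q\cup U$.

By (R2), $Q$ extends generically to $d$-sets of effective level $j-1$ if $\lambda<j$, and of effective level $j$ if $\lambda=j$. By (R3) their links are $\mathsf K_A$ and $\mathsf I_A$, respectively. Hence $Q\cup U$ is an edge for generic $U\in V^{k-|Q|}$ whenever its effective level is $j\pm1$. In particular, $\lambda(Q)$ is unique. Adding generic vertices to a regular set keeps it regular, as long as the size bound and (R2) hold.

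**Lemma 6.1.** *Let $Q$ be regular and $U$ generic, with $|Q|+|U|=k-1$. Every ordering of $Q\cup U$ exits down if its effective level is $j-2$ or $j-1$, and exits up if it is $j$ or $j+1$.*

*Proof.* In the first case, append a generic vertex of $A$ or $B$ to reach effective level $j-1$. This gives an edge. Deleting its first vertex lowers the effective level by $0$ or $1$, by (R1). Repeat until only generic vertices remain. The second case is the same, with $j+1$. ∎

A *base* is a regular set $T$ with $|T|=k-3$ and $\lambda(T)=j-1$. Almost every $(k-3)$-tuple of level $j-1$ is a base, and every base is $A$-divided.

**Lemma 6.2.** *If $T$ is a base and $T+u$ does not support a crossing, then $T+u$ is regular.*

*Proof.* We show by induction on its size that each $Q\subseteq T+u$ containing $u$ is regular. Put $b=\lambda(Q-u)$. Since $Q-u\subseteq T$, (R1) gives $b\le j-1$ and $|Q|-1-b\le k-j-2$. So (R2) holds for both $\lambda=b$ and $\lambda=b+1$. By (R1) again, the values $\lambda(Q-v)$ for $v\in Q$ differ by at most one.

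Suppose they take two values $c$ and $c+1$, at $v$ and $v'$. Let $Q\cup U$ be a generic edge with $c+\ell(U)=j-1$, ordered with $v$ and $v'$ at its ends. By Lemma 6.1 it is a crossing. So such edges form a null set, and $Q$ is regular with $\lambda(Q)=c+1$.

Now suppose all the values equal $b$. Consider a generic $U$ with $|Q|+|U|=k-1$ and $b+\ell(U)=j-1$. We claim that $Q\cup U$ does not have non-null neighbourhoods in both $A$ and $B$.

Otherwise, choose generic neighbours $x\in A$ and $y\in B$, and form the path $xQUy$. Its last $k-1$ vertices omit a vertex of $Q$ and have effective level $j$, so they exit up. Extend the path to the left by $|U|$ steps, each time replacing the vertex that drops out by a generic vertex of the same part. The first $k-1$ vertices now omit a vertex of $Q$ and have effective level $j-1$, so they exit down. Thus $Q$ supports a crossing, and this contradiction proves the claim.

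By Lemma 3.1(d), each generic $d$-set $Q\cup U'$ with $b+\ell(U')=j-1$ has link $\mathsf K_A$ or $\mathsf I_A$. We check that the outcome does not depend on $U'$. For generic $a,a'\in A$, the set $Q\cup U'\cup\{a,a'\}$ is an edge exactly when the link is $\mathsf K_A$. So the outcome is unchanged when an entry of $U'$ in $A$ is exchanged with $a$. For generic $a\in A$ and $b'\in B$, the set $Q\cup U'\cup\{a,b'\}$ is an edge exactly when the link is $\mathsf I_A$. So the outcome is also unchanged when an entry in $B$ is exchanged with $b'$.

If the link is always $\mathsf K_A$, then (R3) holds with $\lambda=b$. If it is always $\mathsf I_A$, then (R3) holds with $\lambda=b+1$. ∎

### 6.2 The exact count

Let $T$ be a base, and let $J$ be its link, a 3-graph on the $N$ vertices outside $T$. A vertex $x$ of $J$ is *$A$-like* if $L_{T+x}=\mathsf K_A$, *$B$-like* if $L_{T+x}=\mathsf I_A$, and a *switch* otherwise. If $T+x$ is regular, then $x$ is $A$-like or $B$-like according as $\lambda(T+x)$ is $j-1$ or $j$.

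The *$A$-degree* and *$B$-degree* of a pair are the measures of its neighbourhoods in $A$ and $B$, taken in $J$. A pair of $A$-like vertices is *shifted* if it has positive $B$-degree. A *gate* is one of the following:

- a switch;
- an edge $aa'b$ of $J$ in which $a,a'$ are $A$-like, $b$ is $B$-like, $aa'$ has positive $A$-degree, and $a'b$ has positive $B$-degree.

**Lemma 6.3.** *Suppose that $T$ does not have two disjoint gates. Then it has exactly one switch, and the following hold.*

(S1) *There is a shifted pair. Every pair of $A$-like vertices that is not shifted has positive $A$-degree.*

(S2) *Let $xy$ be shifted. For every $A$-like $w\notin\{x,y\}$, almost all of $A$ is in the neighbourhood of $xw$. For at least one such $w$, the triple $xyw$ is an edge of $J$.*

*Proof.* There is at most one switch. So the $A$-like and $B$-like vertices form internal sets, which we rename $A$ and $B$ in this proof. Let $p$ and $q$ be their sizes, and put $t=N/3$ and $\delta=1/100$. By saturation, the link of each vertex of $A\cup B$ differs from $\mathsf K_A$ or $\mathsf I_A$, as appropriate, in uniformly $o(n^2)$ pairs.

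Let $Z$ be the switch if there is one. Otherwise let $Z$ be any gate, or empty if there are no gates. Then every gate meets $Z$.

Among pairs avoiding $Z$, let $F$ consist of those in $A$ with fewer than $\delta N$ neighbours in $A$. Let $F'$ consist of those in $A\times B$ with fewer than $\delta N$ neighbours in $B$. Each vertex lies in $o(n)$ pairs of $F\cup F'$. An edge $aa'b$ of type $AAB$ that avoids $Z$ is not a gate, so
$$aa'\in F\qquad\text{or}\qquad ab,\,a'b\in F'. \tag{6.1}$$

Consider a vertex $v\notin Z$. Each pair of $F'$ at $v$ lies in $o(n)$ edges of the second kind in (6.1). It also lies in at least $q-\delta N-o(n)$ non-edges of type $ABB$ that contain no other pair of $F'$ at $v$. So the edges of the second kind at $v$ are outnumbered by non-edges of type $ABB$ at $v$.

Let $e_v$ count the $AAB$ edges at $v$ that meet $Z$. Let $a_v$ count the $AAA$ non-edges at $v$, and let $d_B(xy)$ count the neighbours of $xy$ in $B$. For $x\in A\setminus Z$ and $b\in B\setminus Z$, we obtain
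$$M>(p-1)q+a_x-\sum_{y:\,xy\in F}d_B(xy)-e_x, \tag{6.2}$$
$$M>\binom p2-|F|-e_b. \tag{6.3}$$

If there is a switch, then every $e_v$ is zero. Otherwise $\sum_ve_v=o(n^2)$. Each pair of $F$ lies in at least $p-\delta N-o(n)$ non-edges in $A\setminus Z$ that contain no other pair of $F$. Averaging (6.2) and (6.3) therefore gives
$$M>(p-1)q+\tfrac32|F|-E,\qquad M>\binom p2-|F|-E, \tag{6.4}$$
where $E=0$ if there is a switch and $E=o(n)$ otherwise.

Write $p=p_0+s$, so that $s=o(n)$. The function $g(p)=(p-1)(N-1-p)$ has $g(p_0)=M$, and it decreases by $(1+o(1))t$ at each step in this range. If there is a switch, then $(p-1)q=g(p)$, and (6.4) forces $s\ge1$. If there is none, then $(p-1)q=g(p)+p-1$, and (6.4) forces $s\ge2$. In both cases
$$|F|\le(\tfrac23+o(1))st. \tag{6.5}$$

For $N=3r$, $3r+1$ and $3r+2$, the difference $\binom{p_0+1}2-M$ equals $r$, $2r$ and $1$, respectively. Each further unit of $s$ adds $(2+o(1))t$ to $\binom p2$. Comparing (6.5) with the second inequality of (6.4), we find that $s=1$, $N=3r+2$ and $F\ne\emptyset$. In particular, there is a switch.

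Now $p=2r+1$, $q=r$ and $M=2r^2+r-1$, so (6.2) becomes
$$a_x-\sum_{y:\,xy\in F}d_B(xy)\le r-2. \tag{6.6}$$
Each pair of $F$ at $x$ contributes at least $2r-\delta N-o(n)$ to $a_x$, and at most $r$ to the sum. So $F$ is a matching, and all its pairs are shifted. This proves (S1).

Let $xy$ be shifted. Its $A$-degree is zero, since otherwise a generic neighbour in $B$ would complete a gate avoiding $Z$. So $xy\in F$, and this pair contributes $2r-o(n)$ to $a_x$. By (6.6), there are only $o(n)$ other $AAA$ non-edges at $x$. This gives the first part of (S2). If no triple $xyw$ in $A$ were an edge, the left side of (6.6) would be at least $(2r-1)-r=r-1$. This gives the second part. ∎

### 6.3 Lifting to uniformity $k$

**Lemma 6.4.** *If $K$ is a gate of a base $T$, then $T\cup K$ supports a crossing.*

*Proof.* For a switch, this follows from Lemma 6.2. Let $K=aa'b$, and suppose that $T\cup K$ supports no crossing. Then $T+a$, $T+a'$ and $T+b$ are regular.

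Let $S$ be an ordering of $T+a'$ that ends in $a'$, and let $s$ be its first vertex. Choose generic $g\in A$ and $h\in B$ such that $g\,a\,S\,b\,h$ is a tight path. Its first $k-1$ vertices form $T+a+g$, which exits down. Its last $k-1$ vertices form $P+h$, where $P=(S-s)+b$.

It suffices to show that $P$ is regular with $\lambda(P)\in\{j-1,j\}$, since then $P+h$ exits up and we have a contradiction. This is clear if $T=\emptyset$. Otherwise, (R1) shows that $(T-s)+a'$ is a base if $\lambda(T-s)=j-1$, and that $(T-s)+b$ is a base if $\lambda(T-s)=j-2$. In both cases Lemma 6.2 applies to $P$. ∎

*Proof of Proposition 2.3.* Suppose that there are no two disjoint crossings. Take an infinite sequence of pairwise disjoint bases $T_i$, all empty if $k=3$.

Suppose infinitely many of them have disjoint gates $K_i$ and $K_i'$. Pass to a subsequence along which each coordinate of $(T_i,K_i,K_i')$ is constant or takes distinct values. Then $T_i\cup K_i$ and $T_{i'}\cup K'_{i'}$ are disjoint for suitable $i,i'$, which contradicts Lemma 6.4.

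So by Lemma 6.3, infinitely many $T_i$ have a switch $z_i$. The sets $T_i+z_i$ support crossings, so they pairwise intersect. Hence infinitely many $z_i$ equal a single vertex $z$. A crossing avoiding $z$ would be disjoint from one of these sets $T_i+z$. Thus

$$\text{every crossing contains }z. \tag{6.7}$$

From now on, all chosen vertices avoid $z$. By Lemma 6.4, every gate of a base $T\not\ni z$ contains $z$. So each such base has the unique switch $z$ and satisfies (S1) and (S2). Also, by Lemma 6.2, a base with one vertex added is regular.

**Claim 1.** *Let $x,w$ be $A$-like for a base $T$, and let $s\in T$. Suppose that $xw$ has positive $A$-degree, and that $(T-s)+x$ or $(T-s)+w$ is a base. Then $(T-s)+x+w+g$ exits down, in any order, for generic $g\in A$.*

Indeed, $P=(T-s)+x+w$ is regular, with $\lambda(P)\in\{j-1,j\}$. Suppose $\lambda(P)=j$, and take a generic neighbour $g\in A$ of $xw$. Then $P+g$ exits up and $T+w+g$ exits down. So the edge $T+x+w+g$, ordered with $s$ and $x$ at its ends, is a crossing, contrary to (6.7). Hence $\lambda(P)=j-1$, and Lemma 6.1 applies.

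**Claim 2.** *Let $xy$ be shifted for a base $T$, and let $s\in T$. For a generic neighbour $h\in B$ of $xy$, the set $T'=T-s+h$ is a base for which $xy$ is shifted.*

Suppose first that $(T-s)+x$ is a base. Take $w$ from (S2), and order $T$ so that it ends in $s$. For generic $g\in A$, consider the tight path $g\,w\,x\,T\,y\,h$. Its last $k-1$ vertices form $T+y+h$, which exits up. By Claim 1 it is a crossing, which is impossible. By symmetry, $(T-s)+y$ is not a base either.

So $T-s$, $(T-s)+x$ and $(T-s)+y$ all have effective level $j-2$. Hence $T'$ is a base for which $x$ and $y$ are $A$-like. Moreover, $s$ is $B$-like for $T'$, since $T'+s=T+h$. The pair $xs$ has positive $B$-degree for $T'$, since $L_{T+x}\supseteq B^2$. Finally, $yxs$ is an edge in the link of $T'$. It cannot be a gate, so $xy$ has zero $A$-degree for $T'$. By (S1), $xy$ is shifted for $T'$. This proves Claim 2.

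To finish, take a base $T_0=\{s_1,\dots,s_{k-3}\}$, a shifted pair $xy$, and an edge $xyw$ given by (S2). Using Claim 2, define bases
$$T_l=T_{l-1}-s_l+h_l\qquad(l=1,2,\dots),$$
for each of which $xy$ is shifted. Stop at the first $i$ such that $i=k-3$ or $(T_i-s_{i+1})+w$ is a base.

For each $l\le i$ with $l\ge1$, the set $(T_{l-1}-s_l)+w$ is not a base. By induction it has effective level $j-2$, and $w$ is $A$-like for $T_l$. By (S2), a generic $g\in A$ makes $T_l+x+w+g$ an edge for all $0\le l\le i$. So, for a generic neighbour $h\in B$ of $T_0+x+y$, the sequence
$$h_i\dots h_1\;g\;w\;x\;s_{k-3}\dots s_1\;y\;h$$
is a tight path.

Its last $k-1$ vertices form $T_0+y+h$, which exits up. If $i=k-3$, its first $k-1$ vertices form $T_i+w+g$, which exits down by Lemma 6.1. Otherwise they form $(T_i-s_{i+1})+x+w+g$, which exits down by Claim 1. We have found a crossing that avoids $z$, contradicting (6.7). ∎

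## 7 Space barriers: proof of Proposition 2.4

Here $k=3$, so $N=n$. Put $t=n/3$, and fix standard constants $0<\eta\ll\varepsilon\ll\delta\ll1$. Let $\alpha_v,\beta_v,\gamma_v$ be the densities of $L_v$ among pairs of types $AA$, $AB$ and $BB$. Then
$$4\alpha_v+4\beta_v+\gamma_v\ge5-o(1). \tag{7.1}$$

We adjust the split, moving only $o(n)$ vertices.

- For a barrier of the first kind, put $B=\{v:\beta_v<\eta\}$, and call the types $AAB$ and $BBB$ *full*.
- For a barrier of the second kind, put $A=\{v:\alpha_v<\eta\}$, and call the types $AAB$ and $ABB$ *full*.

In each case, almost all triples of full type are edges. Put $e=3|B|-n=o(n)$.

### 7.1 Blocks

A vertex is *good* if it lies in at most $\varepsilon n^2$ non-edges of full type. A pair is *good* if both its vertices are good and it lies in at most $\delta n$ such non-edges. All but $o(n)$ vertices and $o(n^2)$ pairs are good. Each good vertex lies in at most $\delta^2n$ pairs that are not good. By (7.1), all of $B$ is good in the first kind, and all of $A$ is good in the second.

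We will often use the following extension step. Suppose a path ends in $xy$, where $y$ is good and $xy$ has at least $\delta n$ neighbours in one part. Then we can append a vertex $w$ of that part so that $yw$ is good, while avoiding any $o(n)$ given vertices.

A *block* is a tight path that begins with a good pair of type $AB$ and ends with a good pair of type $BA$. Its *gain* is three times its number of vertices in $B$, minus its total number of vertices.

**Lemma 7.1.** *Suppose that disjoint blocks with $o(n)$ vertices in total cover all vertices that are not good, and have total gain $e$. Then $H$ has a tight Hamilton cycle.*

*Proof.* Among the remaining vertices, there are exactly twice as many in $A$ as in $B$. Arrange the blocks in a cyclic template, separated by non-empty runs of copies of $ABA$. Fill the free positions by a uniformly random bijection that respects the parts. Every three consecutive positions not inside a block have type $AAB$.

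A bad event assigns specified vertices to the free positions among three consecutive ones, so that they form a non-edge. By goodness, the bad events involving a given free position have total probability $O(\delta)$. Those involving a given free vertex have total probability $O(\varepsilon)$.

Call two bad events adjacent if they share a free position or a free vertex. Conditioning on the non-occurrence of events not adjacent to a bad event $\mathcal E$ does not increase its probability. To see this, take any other assignment $\mathcal E'$ to the same positions. Choose a part-preserving permutation that carries $\mathcal E$ to $\mathcal E'$ and fixes all vertices outside both. It maps outcomes of $\mathcal E$ that avoid those events injectively to such outcomes of $\mathcal E'$. The lopsided local lemma [6, 17] now gives an outcome with no bad event. ∎

A vertex $v\in A$ with $\beta_v\ge\eta$ lies in a block of the form $ABAvBA$. A vertex $v\in B$ with $\alpha_v\ge\eta$ lies in a block of the form $ABAAvAABA$. In each case, take a three-edge path of good pairs in $L_v$ and extend it. These blocks have gain zero and can avoid any $o(n)$ other vertices. So any vertices that are not good can always be covered at the end.

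### 7.2 The first kind

By (7.1), almost every $a\in A$ has $\alpha_a\ge1/4-o(1)$. So we can greedily add any $o(n)$ blocks of the form $ABAAABA$, each of gain $-1$. It is therefore enough to find disjoint blocks of total size $o(n)$ and total gain at least $e$. Suppose that this is impossible.

A *bridge* is a tight path on five vertices whose end pairs are good, with exactly one of them inside $B$. There are no two disjoint bridges. Otherwise, extend one greedily inside $B$ by $|e|+20$ vertices and join it to the other through two vertices of $B$. Extending the outer ends then gives a block of gain at least $e$.

Call $v\in A$ a *hinge* if $L_v$ contains at least $\eta n^2$ pairs in $B$ both of whose vertices have at least $\eta n$ neighbours in $A$ within $L_v$. A hinge lies in a block $ABvBA$ of gain $1$ and in a bridge $ABvBB$. Each of these can avoid any $o(n)$ other vertices. So the number $\sigma$ of hinges is at most one, and $e\ge\sigma+1$.

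Let $v\in A$ not be a hinge. The vertices of $B$ with at least $\eta n$ neighbours in $A$ within $L_v$ make up a proportion at least $\beta_v-O(\eta)$ of $B$, and they span few edges of $L_v$. So $\gamma_v\le1-\beta_v^2+O(\eta)$, and hence
$$2(1-\beta_v)+(1-\gamma_v)\ge1+(1-\beta_v)^2-O(\eta). \tag{7.2}$$

Let $A_1$ be the set of good non-hinges in $A$, and let $h$ be the number of other non-hinges in $A$. A pair in $A_1\times B$ is *weak* if it has fewer than $\delta n$ neighbours in $A$. A pair in $B$ is *weak* if it has fewer than $\delta n$ neighbours in $B$. Weak pairs are not good. For $a\in A_1$ and $b,b'\in B$, the extension step gives the following.

1. An edge $abb'$ with neither $ab$ nor $ab'$ weak extends to a block $AbabʹA$ of gain $1$. We call such an edge *useful*.
2. An edge $abb'$ with neither $ab$ nor $bb'$ weak extends to a bridge $Aabb'B$.
3. A pair $ab$ with at least $\delta n$ neighbours in $B$ extends to a bridge $ABabB$.

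A maximal family of disjoint useful edges has fewer than $e$ members. Let $Z$ consist of their vertices, together with those of one bridge if a bridge exists. Then $|Z|\le8e$. Put $A_2=A_1\setminus Z$, $p=|A|-\sigma$ and $q=|B|$. Let $W$ be the number of weak pairs inside $A_2\cup B$.

We bound $\sum_{b\in B}m(b)$ from below, counting each non-edge once for each of its vertices in $B$.

- Let $v\in A\setminus A_2$ be a non-hinge. By (7.2), the non-edges $vbb'$ and $vab$ with $a\in A_2$ contribute at least $q(q-1)-O(\eta)n^2$. If $v$ is not good, they contribute at least $q(q-1)+\varepsilon^2t^2$.
- The triples $abb'$ with $a\in A_2$ contribute $|A_2|q(q-1)$, less twice the number of edges among them. At most $O(\eta en^2)$ of these edges meet $Z$. Every other one contains a weak pair of type $AB$, and by item 3 that pair has fewer than $\delta n$ neighbours in $B$. So there are at most $\delta nW$ other edges.
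- Each of the $W$ weak pairs contributes at least $0.9t$ through non-edges of type $AAB$ or $BBB$ inside $A_2\cup B$. This allows for an $AAB$ triple containing two weak pairs, and a $BBB$ triple containing three.

Dividing by $q$, we obtain
$$M-1\ge p(q-1)+\tfrac12\varepsilon^2th+\tfrac12W-O(\eta en). \tag{7.3}$$

In the relevant range, $p(q-1)$ grows by $(1+o(1))t$ when $q$ grows by one, while $e$ grows by three. If $\sigma=1$, then $e\ge2$ means $q\ge q_0+1$, and $p(q-1)=M$ at $q=q_0+1$. If $\sigma=0$, then $p(q-1)=M+q_0$ at $q=q_0+1$, and a smaller $q$ is possible only if $n\equiv2\pmod3$. So (7.3) leaves two cases:

- $\sigma=1$, $e\le4$ and $p(q-1)=M$;
- $\sigma=0$, $n\equiv2\pmod 3$, $e=1$ and $p(q-1)=M+1$.

In both cases (7.3) gives $h=0$ and $W=O(\eta n)$. So there are at most $\delta n$ weak pairs altogether.

If $\sigma=1$, choose $b\in B$ in no weak pair. Since $m(b)<p(q-1)$, there is an edge $abb'$ with $a\in A_1$. By item 2 it extends to a bridge avoiding the hinge. This gives two disjoint bridges, a contradiction.

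If $\sigma=0$, there is no useful edge, so every $ABB$ edge contains a weak pair of type $AB$. There is an $ABB$ edge, because $p(q-1)>M$. So some $b\in B$ lies in $D\ge1$ weak pairs of type $AB$. This vertex lies in at most $Dq+\delta n$ edges of type $ABB$, and in at least $D(p-2\delta n)$ non-edges of type $AAB$. Hence $m(b)>p(q-1)>M$, again a contradiction.

### 7.3 The second kind

Now blocks $ABABA$ of gain $1$ can be added greedily. So it is enough to find disjoint blocks of total size $o(n)$ and total gain at most $e$. Suppose that this is impossible, so that $f:=-e\ge1$.

A pair in $A$ is *weak* if it has fewer than $\delta n$ neighbours in $B$. A tight path in $A$ with $i$ edges whose end pairs are not weak extends to a block of gain $-i$. Call an edge in $A$ *useful* if it contains at most one weak pair. A maximal family of disjoint useful edges has at most $f-1$ members.

Let $W$ be the number of weak pairs, and put $p=|A|$. At most $O(\eta(f-1)n^2)$ edges in $A$ meet the maximal family. All other edges in $A$ contain two weak pairs, so there are at most $\delta^2nW$ of them. Each weak pair lies in at least $0.9t$ non-edges of type $AAB$. Averaging $m(a)$ over $A$ gives
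$$M-1\ge\binom{p-1}2+\tfrac12W-O(\eta(f-1)n). \tag{7.4}$$

For $n=3r$, $3r+1$ and $3r+2$, the smallest possible $f$ is $3$, $1$ and $2$. At these values, $\binom{p-1}2-M$ equals $r$, $0$ and $1$, respectively. Each increase of $f$ by three adds $(2+o(1))t$ to this difference. So (7.4) forces $n=3r+2$, $f=2$, $\binom{p-1}2=M+1$ and $W=O(\eta n)$. In particular, there are no two disjoint useful edges, and no two-edge path in $A$ has both end pairs non-weak.

Call $a\in A$ *clean* if it lies in no weak pair. All but $O(\eta n)$ vertices of $A$ are clean. Each clean vertex lies in at least two edges inside $A$, and all such edges are useful. Fix a useful edge $Z$. Every edge in $A$ at a clean vertex $a\notin Z$ has the form $azx$ with $z\in Z$.

No pair $zx$ forms edges with two different clean vertices $a,a'$, since $azxa'$ would be a forbidden path. So each vertex plays the role of $x$ for at most three clean vertices. Consequently, all but $O(\eta n)$ clean vertices $a\notin Z$ lie in two edges $azx$ and $az'x'$, with $z,z'\in Z$ and with $x,x'$ clean and outside $Z$. Here $z\ne z'$, as otherwise $xzax'$ would be a forbidden path.

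Fix one such edge $azx$. Choose another such clean vertex whose two edges avoid $a$ and $x$. One of these two edges also avoids $z$. We have found two disjoint useful edges, and this contradiction completes the proof of Proposition 2.4. ∎

## 8 Open problems

The next exact case is $d=k-3$, where the asymptotic threshold is $5/8$ [13]. The natural candidate is again the construction of [8] with a universal vertex. Section 6 suggests looking for an exact count in 4-graphs that can be lifted to all uniformities.

It would also be interesting to combine our setting with that of [15], by imposing the degree condition only on $(k-2)$-sets that lie in an edge and excluding isolated vertices. A set of $\lfloor n/k\rfloor+1$ vertices that meets each edge at most once shows that, for $k\ge4$, the relative threshold is then at least $(1-1/k)^2>5/9$. Is this the correct value?

Finally, how large must $n$ be in Theorem 1.1? A bound polynomial in $k$ would need different methods.
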